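\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{coro}[thm]{Corollary}

\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\numberwithin{equation}{section}

\title[Entire minimal graphs with infinitely many singularities]{Entire minimal graphs with infinitely many isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $n\geq 5$, we construct a globally Lipschitz minimal graph over $\R^n$ in $\R^{n+5}$ whose singular set is a lattice of rank $n-4$. In these dimensions this solves an existence problem raised by Dimler, and five is the lowest dimension in which infinitely many singularities can occur. For each $n \geq 4$, the same method produces a complete embedded minimal hypersurface in $\R^{n+1}$ with Euclidean volume growth whose singular set is a lattice of rank $n-3$.
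\end{abstract}

\maketitle

\section{Introduction}

A Lipschitz minimal graph of codimension one is smooth, and it is a plane if it is entire (\cite{Mo}). In 1977, Lawson and Osserman showed that both statements fail in higher codimension by exhibiting a graphical minimal cone over $\R^4$ (\cite{LO}). Singularities do not occur in lower dimensions (\cite{FC}), and in dimension $n$ the singular set has Hausdorff dimension at most $n-4$ (\cite{D1}). Many more graphical cones are now known, including the families of Xu, Yang, and Zhang (\cite{XYZ}) and a special Lagrangian cone over $\R^5$ (\cite{BOS}). Each of these has a single singular point, and their products have no isolated singular points.

Minimal submanifolds with several isolated singularities have mostly been obtained by gluing. Building on \cite{CHS}, Smale joined strictly stable hypercones in $\R^{n+1}$, $n\geq 7$, by thin bridges (\cite{NS}). Dimler carried this out in arbitrary codimension and obtained the first Lipschitz minimal graphs with multiple isolated singularities (\cite{D2}), and Dimler and Gaia recently found special Lagrangian examples (\cite{DG}). All of these submanifolds have boundary, and the graphs are defined over unions of small domains and thin tubes. In Sec.~7 of \cite{D2}, Dimler raised the problem of finding examples over a ball, and of finding an \emph{entire} Lipschitz minimal graph with multiple isolated singularities.

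Complete examples are known if the graph condition is dropped. In higher codimension there are complex varieties and Pacini's special Lagrangian conifolds (\cite{P}). In codimension one, Tkachev recently found an explicit minimal hypersurface in $\R^4$ with infinitely many Clifford cone singularities (\cite{T}). It descends to a flat four-torus, so its volume growth is not Euclidean. Halavati and Spolaor constructed a non-conical entire example in $\R^9$ with exactly one singular point, and used it to make isolated singularities accumulate after a change of the ambient metric (\cite{HS}).

In this paper, we construct for each $n\geq5$ an entire Lipschitz minimal graph in $\R^{n+5}$ with infinitely many singularities, all of them isolated and conical (Theorem \ref{main}). Restricting it gives a minimal graph over a ball with any prescribed finite number of singularities, and with Lipschitz constant independent of that number (Corollary \ref{ball}). The dimension is sharp, since an entire Lipschitz minimal graph over $\R^4$ has only finitely many singular points (Proposition \ref{sharp}). We also construct, for each $n\geq 4$, a complete embedded minimal hypersurface in $\R^{n+1}$ with Euclidean volume growth and infinitely many isolated singularities (Theorem \ref{hyper}). To our knowledge, these are the first entire Lipschitz minimal graphs, and the first complete embedded minimal hypersurfaces with Euclidean volume growth, that have more than one isolated singularity.

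We do not glue, and we use instability in the place of strict stability. We begin with a smooth entire minimal graph over $\R^4$ that is asymptotic to an unstable cone, and take its product with $\R^k$. Periodic solutions bifurcate from this product, much as Delaunay surfaces bifurcate from a cylinder. We follow the branch globally and show that it must end in a singular solution. There are three main difficulties:
\begin{enumerate}
\item The minimal surface system has no general gradient estimate, so the branch could degenerate by becoming vertical. We show that a symmetric class of solutions which increase in the radial direction obeys an absolute Lipschitz bound (Sec.~3.1).
\item The period is an unknown, and it could tend to zero or to infinity along the branch. Our solutions are monotone, hence stable, on each half period. Together with the instability of the cone, this bounds the period (Sec.~4.2).
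\item The limit could be singular along a set of positive dimension. We show that a singularity near which there is a bounded positive Jacobi field is removable (Sec.~3.3). This leaves one singular point in each period cell.
\end{enumerate}

Several ingredients are borrowed. The cone and its smoothing are from \cite{XYZ} (see also \cite{DY}), and the instability of the cone is known (\cite{NZ}). Following a branch with a fixed nodal pattern to a singular limit is the classical route to the Stokes wave of greatest height (\cite{To}). Fouladgar and Simon used degree theory to produce singular minimal hypersurfaces with boundary (\cite{FS}), and we rely on their estimates in Sec.~6. The growth of positive Jacobi fields near a singularity is a familiar tool in codimension one (e.g. \cite{S2}).

\section{Preliminaries}

\subsection{Notation}
A Lipschitz map $u:\Omega\subset\R^n\to\R^m$ is a \emph{stationary solution} to the minimal surface system if its graph is a stationary varifold. Where $u$ is $C^2$, this is equivalent to
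\begin{equation}\label{MSS}
g^{ij}u_{x^ix^j}=0,\qquad g_{ij}=\delta_{ij}+u_{x^i}\cdot u_{x^j}.
\end{equation}
A point is \emph{regular} if $u$ is smooth, hence analytic, near it. The remaining points form $\sing u$. We use the monotonicity formula, Allard's theorem (\cite{A}), and the elliptic theory in \cite{GT} freely.

Throughout, $k\geq1$ and $\one:=(1,\ldots,1)\in\R^k$. Positive constants $c,C$ depend at most on $k$, and a constant is \emph{absolute} if it does not depend on $k$ either. A \emph{blow-up} (\emph{blow-down}) of a function is a locally uniform limit of rescalings of its graph about a fixed point, with scale tending to zero (infinity).

\subsection{Weighted Minimal Graphs}
Both constructions reduce to a scalar equation for a function $f(r,y)$, where $r>0$ and $y\in\R^k$. Let $W(r,s)>0$ be a weight, and set
$$
\ell:=\log W,\qquad v:=\sqrt{1+|Df|^2},\qquad g^{ab}:=\delta_{ab}-v^{-2}f_af_b,
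$$
where $a,b$ run over the variables $(r,y)$. The Euler--Lagrange equation of $\int W(r,f)\,v$ is
\begin{equation}\label{E}
g^{ab}f_{ab}+\ell_r(r,f)f_r-\ell_s(r,f)=0.
\end{equation}
Let $M=\{s=f(r,y)\}$ be the graph of a solution, with unit normal $\nu=v^{-1}(-Df,1)$ and second fundamental form $A$. Write $\nabla$ for the gradient on $M$, and set
$$
\Delta_W:=\Delta_M+\nabla\ell\cdot\nabla,\qquad V:=|A|^2-D^2\ell(\nu,\nu).
$$
Equation \eqref{E} says that $\Div_M\nu=-D\ell\cdot\nu$. Hence, for an ambient function $\Phi$ and a constant vector $e$, the usual formulas for $\Delta_M\Phi$ and $\Delta_M\nu$ become
\begin{align}
\Delta_W\Phi&=\tr_MD^2\Phi+D\ell\cdot D\Phi,\label{Phi}\\
\Delta_W(\nu\cdot e)&=-V\,\nu\cdot e-D^2\ell(\nu,e).\label{nu}
\end{align}

\subsection{Stability}
Let $\cL_f$ be the linearization of \eqref{E} at a solution $f$. Then
\begin{equation}\label{jac}
\cL_f w=v\,(\Delta_W+V)(w/v),
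\end{equation}
and $-(W/v)\cL_f$ is the symmetric operator associated with the second variation
\begin{equation}\label{Q}
Q(w):=\int\Big(\frac Wv g^{ab}w_aw_b+2\frac{W_s}{v}f_aw_aw+W_{ss}\,v\,w^2\Big).
\end{equation}
Solutions to $\cL_fw=0$ are called \emph{Jacobi fields}. The derivatives $f_{y_i}$ are Jacobi fields. Our weights are homogeneous, so $rf_r+y\cdot D_yf-f$ is one as well.

We say that $f$ is \emph{stable} in a connected open set if it has a positive Jacobi field there. By the Harnack inequality, stability passes to limits under smooth convergence on compact subsets.

\subsection{Equivariant Graphs}
Let $q:\mathbb S^3\to\mathbb S^2$ be the Hopf map. Identify $\R^5$ with the trace-free symmetric $3\times3$ matrices, and set
$$
\eta:=\sqrt{3/2}\,\big(q\otimes q-\tfrac13I\big):\mathbb S^3\to\mathbb S^4 .
$$
The map $\eta$ is constant on the Hopf circles and stretches the directions orthogonal to them by $\sqrt{12}$. Moreover, $\Delta_{\mathbb S^3}\eta=-24\eta$, and $|x|^4\eta(x/|x|)$ is a polynomial map. We look for solutions on $\R^n=\R^4\times\R^k$ of the form
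\begin{equation}\label{ansatz}
u(x,y)=f(r,y)\,\eta(x/r),\qquad r=|x|.
\end{equation}
In an orthonormal frame adapted to the Hopf fibration, the metric in \eqref{MSS} is block diagonal. Its blocks are $\delta_{ab}+f_af_b$, then $1$, then twice $1+12f^2/r^2$. It follows that
$$
g^{ij}u_{x^ix^j}=\Big(g^{ab}f_{ab}+\frac{f_r}{r}+\frac{2rf_r-24f}{r^2+12f^2}\Big)\eta .
$$
Thus, for $r>0$, the system \eqref{MSS} is the equation \eqref{E} with the weight
\begin{equation}\label{weight}
W(r,s)=r(r^2+12s^2).
\end{equation}
We use this weight until the end of Sec.~5. For $s\geq0$ it satisfies
\begin{equation}\label{ell}
\ell_r\geq\frac1r,\qquad 0\leq\ell_s=\frac{24s}{r^2+12s^2}\leq\min\Big\{\frac{\sqrt{12}}r,\frac2s\Big\},\qquad r|D\ell|+r^2|D^2\ell|\leq C
\end{equation}
with $C$ absolute. The only positive solution of the form $f=\varphi_0r$ has $\varphi_0=\sqrt7/2$. We denote the corresponding cone over $\R^4$ by $\mathbf C$. It is the cone of type $(3,2,4)$ in \cite{XYZ}.

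To work across the \emph{axis} $\{r=0\}$, we write $f=r^4h$ and regard $h$ as a function of $(z,y)\in\R^{12}\times\R^k$ that is radial in $z$, with $r=|z|$. We have
$$
f_{rr}+\frac3rf_r-\frac{24}{r^2}f+\Delta_yf=r^4\Delta h .
$$
Set $\tilde P:=|z|^2Dh+4hz$ and $P:=D(|z|^4h)=|z|^2\tilde P$. Dividing \eqref{E} by $r^4$ gives
\begin{equation}\label{heq}
\Big(\delta_{ij}-\frac{P_iP_j}{1+|P|^2}\Big)h_{ij}=B(z,h,Dh),
\end{equation}
where
$$
B=\frac{2(D|z|^4\cdot\tilde P)(Dh\cdot\tilde P)+h\,D^2|z|^4(\tilde P,\tilde P)}{1+|P|^2}+\frac{12|z|^4h^2(2z\cdot Dh-16h)}{1+12|z|^6h^2}.
$$
This is a quasilinear elliptic equation with smooth coefficients, and $B(z,0,0)=0$. We call $f$ a \emph{regular solution} if $f=r^4h$ for a smooth radial solution $h$ of \eqref{heq}. In this case $u$ is smooth across the axis.

\subsection{Main Results}
\begin{thm}\label{main}
Let $n\geq5$. There is a Lipschitz stationary solution $u:\R^4\times\R^{n-4}\to\R^5$ to the minimal surface system such that
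$$
\sing u=\{0\}\times\Z^{n-4}.
$$
It is periodic with respect to this lattice, and:
\begin{itemize}
\item[(a)] its Lipschitz constant is bounded by an absolute constant;
\item[(b)] at each singular point its graph has a unique tangent cone, which is a non-flat Lipschitz graph that is smooth away from the vertex;
\item[(c)] the tangent cone at infinity of its graph is $\mathbf C\times\R^{n-4}$.
\end{itemize}
\end{thm}

\begin{coro}\label{ball}
For each $n\geq5$ and $N\in\mathbb N$, there is a stationary solution $u:B_1\subset\R^n\to\R^5$ that is analytic near $\partial B_1$ and has exactly $N$ singular points. Its Lipschitz constant is bounded independently of $n$ and $N$.
\end{coro}

The next statement is a standard consequence of the partial regularity theory. It shows that both the dimension and the rank in Theorem \ref{main} are optimal.

\begin{prop}\label{sharp}
Let $u:\R^n\to\R^m$ be a Lipschitz stationary solution. If $n=4$, then $\sing u$ is finite. If $n\geq5$, then $\sing u$ contains no lattice of rank $n-3$.
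\end{prop}

\begin{thm}\label{hyper}
Let $n\geq4$. There is a Lipschitz function $f\geq0$ on $\R^2\times\R^{n-3}$ such that
$$
\Sigma_f:=\{(x,y,z)\in\R^2\times\R^{n-3}\times\R^2:|z|=f(x,y)\}
$$
is a stationary hypersurface in $\R^{n+1}$ whose singular set is $\{0\}\times\Z^{n-3}\times\{0\}$. It is closed and connected, and it is smooth and embedded away from this lattice. It has Euclidean volume growth, and its tangent cone at infinity is $\{|x|=|z|\}$.
\end{thm}

\section{Estimates and Regularity for the Reduced Equation}

\subsection{Lipschitz Estimates}
The following bound does not depend on the size of the domain, the period, or the boundary value.

\begin{prop}\label{lip}
There is an absolute constant $\Lambda$ with the following property. Let $f$ be a regular solution on $\{r\leq\rho\}$ that is periodic in each $y_i$. Suppose $f$ equals a constant $\beta$ on $\{r=\rho\}$, and $f_r>0$ for $0<r\leq\rho$. Then $|Df|\leq\Lambda$.
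\end{prop}

\begin{proof}
By periodicity, all the extrema below are attained. All constants in this proof are absolute.

\emph{Step 1: $\beta\leq4\rho$.} Let $\Phi:=r^2-\frac14(s-\frac\beta2)^2$. By \eqref{Phi} and \eqref{ell},
$$
\Delta_W\Phi\geq-\tfrac12+2r\ell_r-\tfrac12s\ell_s\geq\tfrac12,
$$
so $\Phi|_M$ has no maximum in $\{0<r<\rho\}$. It is negative on the axis and positive where $f=\beta/2$. Its boundary value $\rho^2-\beta^2/16$ is therefore positive.

\emph{Step 2: $f_r\leq4$ on $\{r=\rho\}$.} The function $f-\beta+4(\rho-r)$ vanishes for $r=\rho$, and it is nonnegative on the axis by Step 1. At an interior minimum we would have $f_r=4$ and $D^2f\geq0$. Then \eqref{E} would give $0\geq4\ell_r-\ell_s\geq(4-\sqrt{12})/r$, which is false. The function is thus nonnegative, and the claim follows.

\emph{Step 3: $f_r\leq10$.} Set $p:=f_r$, $\varphi:=f/r$, and $E:=1+12\varphi^2$. Along $M$ we compute
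$$
r^2E^2\ell_{rr}=-E^2+2E-4,\qquad r^2E^2\ell_{rs}=-48\varphi,\qquad r^2E^2\ell_{ss}=48-24E .
$$
Differentiating \eqref{E} in $r$ shows that, wherever $Dp=0$,
\begin{equation}\label{peq}
r^2E^2\,g^{ab}p_{ab}=(E^2-26E+52)\,p+48\varphi\,(p^2-1).
\end{equation}
Suppose $\max p>10$. Since $p=0$ on the axis, Step 2 shows that the maximum is interior, so the right-hand side of \eqref{peq} is nonpositive there. This forces $E^2-26E+52<0$. Hence $E>2$ and $48\varphi>13$. As $E^2-26E+52\geq-117$ for all $E$, we obtain $13(p^2-1)\leq117p$. This is impossible for $p>10$.

\emph{Step 4: the full gradient.} Regard $\varphi=s/r$ as an ambient function. By Step 3, we have $0\leq\varphi\leq10$ on $M$, and the $r$ and $s$ components of $\nu$ are at most $10/v$ in absolute value. Since $\ell$ depends only on $(r,s)$, formulas \eqref{Phi}, \eqref{nu}, and \eqref{ell} give
$$
\Delta_W\frac1v\leq\frac{C}{r^2}\,\frac1v,\qquad\Delta_W\varphi\geq-\frac C{r^2}.
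$$
In addition, $|D\varphi|\geq1/r$ and $|D\varphi\cdot\nu|\leq101/(rv)$. Thus $|\nabla\varphi|^2\geq1/(2r^2)$ wherever $v\geq150$.

Fix $K$ with $\frac12K^2-CK>C$. At an interior maximum of $ve^{K\varphi}$ we have
$$
K^2|\nabla\varphi|^2+K\Delta_W\varphi=e^{-K\varphi}\Delta_We^{K\varphi}\leq v\,\Delta_W\frac1v\leq\frac C{r^2},
$$
so $v<150$ there. On the axis $v=1$, and on $\{r=\rho\}$ we have $v\leq\sqrt{17}$. We conclude that $v\leq150e^{10K}=:\Lambda$.
\end{proof}

\subsection{Compactness}
\begin{defn}
Let $U\subset\R^k$ be open and $0<\rho\leq\infty$. A continuous function $f$ on $[0,\rho)\times U$ is admissible if it is a smooth solution to \eqref{E} for $r>0$ and
$$
f(0,y)=0,\qquad f_r\geq0,\qquad|Df|\leq\Lambda .
$$
It is entire if $\rho=\infty$ and $U=\R^k$.
\end{defn}

If $f$ is admissible, the map $u$ in \eqref{ansatz} satisfies $|Du|\leq4\Lambda$. Locally, the part of its graph above $\{r<\delta\}$ has area $O(\delta^4)$. A cut-off argument then shows that $u$ is a stationary solution, including across the axis.

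By the interior estimates for scalar equations (\cite{GT}, Ch.~6 and 13), every sequence of admissible functions has a subsequence that converges locally uniformly, and smoothly in $\{r>0\}$, to an admissible function. By the area bound, the graphs of the maps $u$ converge as multiplicity one varifolds. In particular, the monotonicity formula shows that blow-ups at points of the axis, and blow-downs, are homogeneous of degree one.

\begin{lem}\label{eps}
There is $\theta_0>0$ such that, if $f$ is admissible on $[0,2\delta)\times B_{2\delta}(y_0)$ and $f(\delta,y_0)\leq\theta_0\delta$, then $u$ is smooth in $B_{\delta/2}((0,y_0))$. In this ball, $|D^ju|\leq C_j\delta^{1-j}$ for each $j$, and $f\leq Cr^2/\delta$.
\end{lem}

\begin{proof}
We may assume $\delta=1$. Consider admissible functions with $f_j(1,y_0)\to0$. Any limit $f$ is nonnegative and vanishes at $(1,y_0)$. Since $0\leq\ell_s(r,f)\leq24f/r^2$, the strong maximum principle gives $f\equiv0$. The graphs therefore converge to a multiplicity one plane. By Allard's theorem, $u_j\to0$ in $C^{1,\alpha}(B_1((0,y_0)))$.

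It follows that, for $\theta_0$ small, the $C^{1,\alpha}$ norm of $u$ on this ball is at most one. Elliptic regularity gives the derivative bounds. The last bound holds because $u$ is even in $x$ and vanishes on the axis.
\end{proof}

For the same reason, $f(r,y_0)=O(r^2)$ whenever $(0,y_0)$ is a regular point. Thus,
\begin{equation}\label{regcrit}
(0,y_0)\text{ is regular}\iff\liminf_{r\to0}\frac{f(r,y_0)}{r}=0 .
\end{equation}

\subsection{Removable Singularities}
We first record the effect of the instability of $\mathbf C$.

\begin{lem}\label{liouville}
Let $f\not\equiv0$ be entire and admissible.
\begin{itemize}
\item[(a)] If $f$ is independent of $y$, then $f(r)/r\to\varphi_0$ as $r\to\infty$, and $f$ is not stable in $\{r>0,\ y_1>0\}$.
\item[(b)] If $f$ is nonincreasing in each $y_i$, then $f$ is not stable in $\{r>0\}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) A blow-down is homogeneous and independent of $y$, so it is $0$ or $\varphi_0r$. If it were $0$, the graph of $u$ would have density one at infinity, and the monotonicity formula would give $f\equiv0$. Hence every blow-down is $\varphi_0r$, and it suffices to show that this solution is not stable in $\{r>0,\ y_1>0\}$. Direct computation gives
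$$
\cL_{\varphi_0r}w=\frac4{11}\Big(w_{rr}+\frac3rw_r+\frac9{4r^2}w\Big)+\Delta_yw .
$$
Consider $w=r^{-1}\cos(\log r)\prod_i\sin(\delta y_i)$ on the box where $|\log r|<\pi/2$ and $0<y_i<\pi/\delta$. It is positive in the box and vanishes on its boundary. For $\delta$ small,
$$
\cL_{\varphi_0r}w=\Big(\frac1{11r^2}-k\delta^2\Big)w>0 .
$$
Translate the box slightly so that its closure lies in $\{y_1>0\}$. If $J$ were a positive Jacobi field, then $w/J$ would have a positive interior maximum, which is impossible.

(b) As $\tau\to\infty$, the functions $f(r,y-\tau\one)$ increase to an admissible function $f_\infty\geq f$. If $|y_i|\leq R$ for each $i$, then
$$
f(r,-(\tau-R)\one)\leq f(r,y-\tau\one)\leq f(r,-(\tau+R)\one),
$$
so $f_\infty$ is independent of $y$. If $f$ were stable, $f_\infty$ would be stable too, contrary to (a).
\end{proof}

The next lemma concerns a general cone. We will use it again in Sec.~6.

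\begin{lem}\label{growth}
Let $\Sigma$ be a connected Riemannian manifold, not necessarily complete, and let $W>0$ and $V$ be smooth functions on $\Sigma$. Set
$$
L_\Sigma:=W^{-1}\Div(W\nabla\,\cdot)+V,\qquad q(\psi):=\int_\Sigma(|\nabla\psi|^2-V\psi^2)W .
$$
Suppose $q(\psi)<0$ for some compactly supported Lipschitz function $\psi$. If $n\geq3$ and $Z>0$ solves
\begin{equation}\label{polar}
Z_{\varrho\varrho}+\frac{n-1}{\varrho}Z_\varrho+\frac1{\varrho^2}L_\Sigma Z=0\quad\text{on }(0,\infty)\times\Sigma,
\end{equation}
then $Z(\varrho,\sigma)\to\infty$ as $\varrho\to0$, for each $\sigma\in\Sigma$.
\end{lem}

\begin{proof}
Choose a smooth connected domain $\Omega\Subset\Sigma$ containing the support of $\psi$. Its first Dirichlet eigenfunction $\chi>0$ satisfies $L_\Sigma\chi=\mu\chi$ with $\mu>0$. Set $I(\varrho):=\int_\Omega Z\chi W>0$. The outer normal derivative of $\chi$ is nonpositive, so Green's formula gives
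$$
(\varrho^{n-1}I')'\leq-\mu\varrho^{n-3}I<0 .
$$
If $I'(\varrho_0)>0$ for some $\varrho_0$, then $I'$ is at least a positive multiple of $\varrho^{1-n}$ on $(0,\varrho_0)$, and $I$ is negative near zero. Hence $I'\leq0$, and $I\geq I(1)$ on $(0,1]$. Integrating the inequality from zero yields
$$
I'(\varrho)\leq-\frac{\mu I(1)}{(n-2)\varrho}\quad\text{for }\varrho\leq1 .
$$
Thus $I\to\infty$ as $\varrho\to0$. Since \eqref{polar} is scale invariant, the Harnack inequality bounds $I(\varrho)$ by a fixed multiple of $Z(\varrho,\sigma)$.
\end{proof}

\begin{prop}\label{removable}
Let $f$ be admissible near $(0,y^*)$. Suppose that for each $i$, near this point, $f$ is either nonincreasing in $y_i$ or even about $y_i=y_i^*$. If $f$ has a bounded positive Jacobi field $J$ on $(0,\delta)\times B_\delta(y^*)$ for some $\delta>0$, then $(0,y^*)$ is a regular point.
\end{prop}

\begin{proof}
Translate so that $y^*=0$, and suppose that the origin is singular. Since $J$ is bounded, we may choose $\tau_j\to0$ such that $J(\tau,0)\leq2J(\tau_j,0)$ for all $\tau\leq\tau_j$. After passing to a subsequence,
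$$
\tau_j^{-1}f(\tau_j\,\cdot)\to\bar f\quad\text{and}\quad\frac{J(\tau_j\,\cdot)}{J(\tau_j,0)}\to\bar J .
$$
Here $\bar f$ is entire, admissible, and homogeneous, and $\bar f\not\equiv0$ by \eqref{regcrit}. By the Harnack inequality, $\bar J$ is a positive Jacobi field for $\bar f$ on $\{r>0\}$, and
\begin{equation}\label{Jbound}
\bar J(r,0)\leq2\quad\text{for }r\leq1 .
\end{equation}
By Lemma \ref{liouville}(b), $\bar f$ is not nonincreasing in every variable. There is thus an $i$ such that $\bar f$ is even in $y_i$ and is not independent of $y_i$.

Let $\Sigma$ be the intersection of the unit sphere with the graph of $\bar f$ over $\{r>0\}$. It is connected. The graph has dimension $k+1$ and $W$ has degree three. By \eqref{jac}, the Jacobi equation for $Z=w/v$ therefore takes the form \eqref{polar} in polar coordinates, with $n=k+4$. The function $\omega:=\bar f_{y_i}/v$ is a solution of degree zero. Hence $L_\Sigma\omega=0$, $|\omega|\leq1$, and $\omega$ changes sign.

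We claim that $q$ takes a negative value. Let $\zeta_\epsilon$ be a cut-off function that vanishes for $r<\epsilon$ and equals one for $r>2\epsilon$. Testing the equation for $\omega$ with $\zeta_\epsilon^2\omega^+$ and using $W\leq Cr^3$ gives
$$
q(\zeta_\epsilon\omega^+)=\int_\Sigma(\omega^+)^2|\nabla\zeta_\epsilon|^2W\leq C\epsilon^2 .
$$
Suppose $q$ were nonnegative. The Cauchy--Schwarz inequality for $q$ would then show, as $\epsilon\to0$, that $\omega^+$ is a weak solution to $L_\Sigma\omega^+=0$. This contradicts the strong maximum principle, and the claim follows.

Lemma \ref{growth} now applies to $Z=\bar J/v$ and contradicts \eqref{Jbound}.
\end{proof}

\section{The Bifurcation Problem}

\subsection{The Branch}
We begin with the solutions that are independent of $y$. For these, \eqref{heq} has the form $h''+11h'/r=G(r,h,h')$ with $G$ smooth. It has a unique regular local solution for each value of $h(0)$. Let $S=r^4h$ be the solution with $h(0)=1$.

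At a first positive zero of $S'$, equation \eqref{E} would give $S''=\ell_s>0$, which is impossible. Hence $S'>0$. By Proposition \ref{lip}, $S$ is entire and admissible. By uniqueness, each regular solution independent of $y$ with $h(0)>0$ is of the form $S(\tau r)/\tau$.

The quotient $S(\tau)/\tau$ is positive. It behaves like $\tau^3$ near zero, and it tends to $\varphi_0$ at infinity by Lemma \ref{liouville}(a). We may therefore fix $\theta\in(0,\theta_0/2]$ so small that $S(\tau)/\tau=\theta$ has exactly one solution $\tau_\theta$, and $S(\tau)/\tau$ has positive derivative there. Set
$$
f_0(r):=S(\tau_\theta r)/\tau_\theta=r^4h_0(r).
$$
Then $f_0$ is the only positive regular solution independent of $y$ with $f_0(1)=\theta$. The Jacobi field $rf_0'-f_0$ is positive near $r=0$ and at $r=1$. By Lemma \ref{liouville}(a), it has a first positive zero $r_0$.

The linearization of \eqref{heq} at $h_0$ is $\cL_0+\Delta_y$. Here $\cL_0$ is a radial operator in $z$ that is symmetric for the measure $r^8(W/v)\,dr$. Fix $\rho>\max\{r_0,2\}$. Let $\lambda_1$ be the largest radial Dirichlet eigenvalue of $\cL_0$ on $B_\rho\subset\R^{12}$, so that $\cL_0\psi_1=\lambda_1\psi_1$ with $\psi_1>0$. This eigenvalue is zero on $B_{r_0}$. Hence $\lambda_1>0$, and we set $L_*:=\lambda_1^{-1/2}$.

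We look for solutions of period $2\pi L$, with $L>0$ unknown. Write $y=Lt$, where $t\in\T^k:=(\R/2\pi\Z)^k$. Call a function on $\overline B_\rho\times\T^k$ \emph{invariant} if it is radial in $z$ and unchanged by permutations and sign changes of $t_1,\ldots,t_k$. Fix $\alpha\in(0,1)$. Let $\mathcal Y$ be the space of invariant $C^{0,\alpha}$ functions, and set
$$
\mathcal X:=\{w\in C^{2,\alpha}\text{ invariant}: w\text{ is constant on }\{r=\rho\},\ w(o)=0\},
$$
where $o$ is a point with $r=1$ and $t=\frac\pi2\one$. Define a smooth map
$$
F:(0,\infty)\times\mathcal X\to\mathcal Y
$$
by evaluating the difference of the two sides of \eqref{heq} on $h=h_0+w$. Then $F(L,0)=0$. Each zero of $F$ gives a periodic regular solution $f$ that is constant on $\{r=\rho\}$ and satisfies
\begin{equation}\label{norm}
f(1,\tfrac{\pi L}2\one)=\theta .
\end{equation}
Note that the boundary value is not prescribed. The normalization \eqref{norm} takes its place.

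We use the local theorem of Crandall and Rabinowitz (\cite{CR}) and the global alternative of Rabinowitz (\cite{R}), in the following form for Fredholm maps.

\begin{thm}[\cite{SW}, Theorem 4.3]\label{SW}
Let $\mathcal X,\mathcal Y$ be Banach spaces, let $\mathcal O\subset\R\times\mathcal X$ be open and connected, and let $F:\mathcal O\to\mathcal Y$ be smooth with $F(L,0)=0$. Suppose $D_wF$ is Fredholm of index zero at each point of $\mathcal O$. Suppose also that the kernel of $D_wF(L_*,0)$ is spanned by $w_*\neq0$, and that $\partial_LD_wF(L_*,0)w_*$ is not in the range of $D_wF(L_*,0)$.

Let $\mathscr S$ be the closure in $\mathcal O$ of $\{F=0,\ w\neq0\}$. Then, near $(L_*,0)$, the set $\mathscr S$ is a curve $(L(\epsilon),\epsilon w_*+o(\epsilon))$ with $L(0)=L_*$. The component of $\mathscr S$ containing $(L_*,0)$ is either not compact or contains a point $(L,0)$ with $L\neq L_*$.
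\end{thm}

\begin{lem}\label{hyp}
The map $F$ satisfies the hypotheses of Theorem \ref{SW} with $w_*=\psi_1\sum_i\cos t_i$.
\end{lem}

\begin{proof}
Subtracting the boundary value identifies $\mathcal X$ with the invariant functions that vanish on $\{r=\rho\}$. This changes $D_wF$ by an operator of rank at most one. Hence $D_wF$ is Fredholm of index zero.

We have $D_wF(L,0)=\cL_0+L^{-2}\Delta_t$. Let $w$ be in the kernel for $L=L_*$, with Fourier coefficients $w_m(r)$, $m\in\Z^k$. For $m\neq0$ we have
$$
\cL_0w_m=|m|^2\lambda_1w_m,\qquad w_m(\rho)=0 .
$$
Thus $w_m=0$ unless $|m|=1$, and by invariance these terms add up to a multiple of $w_*$. The coefficient $w_0$ is a multiple of $r^{-4}(rf_0'-f_0)$, which does not vanish at $r=1$. Since $w(o)=w_*(o)=0$, we get $w_0=0$.

Finally, $\partial_LD_wF(L_*,0)w_*=2L_*^{-3}w_*$. This is not in the range, because the range is orthogonal to $w_*$ for the measure $r^8(W/v)\,dr\,dt$.
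\end{proof}

Let $U:=B_\rho\times(0,\pi)\times\T^{k-1}$. Define $\mathscr P=\mathscr P_\rho$ to be the set of zeros of $F$ such that
\begin{equation}\label{P}
4h+z\cdot Dh>0\ \text{ on }\overline B_\rho\times\T^k,\qquad h_{t_1}<0\ \text{ in }U .
\end{equation}
The first condition says that $r^{-3}f_r>0$. By Proposition \ref{lip}, the solutions in $\mathscr P$ are admissible. By invariance, they are decreasing in each $y_i\in(0,\pi L)$. They are stable in $\{0<r<\rho,\ 0<y_1<\pi L\}$, since $-f_{y_1}$ is a positive Jacobi field there.

\begin{prop}\label{noncompact}
The set $\mathscr P$ is not precompact in $(0,\infty)\times\mathcal X$.
\end{prop}

\begin{proof}
The shift $t\mapsto t+\pi\one$ preserves $\mathcal X$ and the zeros of $F$, and it reverses the second inequality in \eqref{P}. Let $\mathscr P'$ be the image of $\mathscr P$, and set
$$
\mathscr Q:=\mathscr P\cup\mathscr P'\cup\{(L_*,0)\}.
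$$
We show that $\mathscr Q$ is open and closed in $\mathscr S$. It then contains the component of $(L_*,0)$. Since it contains no other point with $w=0$, Theorem \ref{SW} shows that $\mathscr Q$ is not compact, which proves the proposition.

\emph{$\mathscr Q$ is open.} We use the following standard fact. Suppose the functions $J_j$ solve uniformly elliptic linear equations in $U$, with uniformly Lipschitz leading coefficients and uniformly bounded lower order coefficients. Suppose $J_j\geq0$ on $\partial U$, and $J_j$ converges locally uniformly to a positive function. Then $J_j>0$ in $U$ for large $j$. Indeed, the measure of $\{J_j<0\}$ tends to zero. Testing the equation with $J_j^-$ and using the Sobolev inequality gives $J_j^-=0$, and the strong maximum principle applies.

For each zero of $F$, the function $h_{t_1}$ solves the linearization of \eqref{heq} and vanishes on $\partial U$. The first condition in \eqref{P} is open. Hence the zeros of $F$ near a point of $\mathscr P$ lie in $\mathscr P$, and likewise for $\mathscr P'$. Along the curve in Theorem \ref{SW}, we have $-h_{t_1}/\epsilon\to\psi_1\sin t_1$, and $h_0$ satisfies the first condition in \eqref{P}. The curve therefore lies in $\mathscr P$ for small $\epsilon>0$, and in $\mathscr P'$ for small $\epsilon<0$.

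\emph{$\mathscr Q$ is closed.} Let $(L_j,w_j)\in\mathscr P$ converge to $(L,w)$. The limit satisfies $f_r\geq0$, $h\geq0$, and $h(o)=\theta$. Since $B(z,0,0)=0$, the strong maximum principle gives $h>0$. In particular, the first condition in \eqref{P} holds on the axis.

At a zero of $p=f_r$ with $0<r<\rho$, the left-hand side of \eqref{peq} would be nonnegative and the right-hand side negative. At a zero with $r=\rho$, we would have $Df=0$ and $D_y^2f=0$. Then $f_{rr}=\ell_s>0$ by \eqref{E}, contradicting $f_r\geq0$. The first condition in \eqref{P} thus holds everywhere.

By the strong maximum principle, either $h_{t_1}<0$ in $U$, so that $(L,w)\in\mathscr P$, or $h_{t_1}\equiv0$. In the second case $h$ is independent of $t$, so $w=0$. Divide the functions $-\partial_{t_1}h_j$ by their suprema. By the Schauder estimates, a subsequence converges to a nonzero solution of
$$
(\cL_0+L^{-2}\Delta_t)J=0
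$$
that is odd in $t_1$, nonnegative in $U$, and zero on $\{r=\rho\}$. Integrating against $\psi_1\sin t_1$ gives $L^{-2}=\lambda_1$. Hence $(L,w)=(L_*,0)$. The same holds for $\mathscr P'$ by symmetry.
\end{proof}

\subsection{Bounds for the Period}
\begin{prop}\label{period}
There are positive constants $\rho_0$, $L_-$, and $L_+$ such that $L_-\leq L\leq L_+$ on $\mathscr P_\rho$ for all $\rho\geq\rho_0$.
\end{prop}

\begin{proof}
Suppose there are solutions $f_j$ in $\mathscr P_{\rho_j}$ with $\rho_j\to\infty$ and $L_j\to\infty$. Translate the point $y=\frac{\pi L_j}2\one$ to the origin. A subsequence converges to an entire admissible function that is nonincreasing in each $y_i$ and stable in $\{r>0\}$. It is nonzero by \eqref{norm}. This contradicts Lemma \ref{liouville}(b), and gives $\rho_0$ and $L_+$.

For the lower bound, suppose $\pi\Lambda\sqrt k\,L\leq\theta$. By \eqref{norm}, we have $f(1,y)\leq2\theta\leq\theta_0$ for all $y$. Lemma \ref{eps} gives $f\leq Cr^2$ for $r<\frac12$. Together with \eqref{ell}, this shows that $\ell_s(r,f)\leq C$ everywhere.

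The Jacobi field $J=f_{y_1}$ vanishes for $r=\rho$ and for $y_1\in\{0,\pi L\}$, and it is $O(r^4)$ near the axis. Integrate over the region where $0<r<\rho$, $0<y_1<\pi L$, and the other $y_i$ range over one period. Using \eqref{Q}, $W_{ss}\geq0$, and $r^3\leq W\leq Cr^3$, we find
$$
0=Q(J)\geq\int W\big(v^{-3}|DJ|^2-2\ell_s|J||DJ|\big)\geq c\int r^3|DJ|^2-C\int r^3J^2 .
$$
The Poincar\'e inequality in $y_1$ gives $\int r^3|DJ|^2\geq L^{-2}\int r^3J^2$. Since $J\not\equiv0$, it follows that $L^2\geq c/C$.
\end{proof}

The only remaining way to lose compactness is to form a singularity.

\begin{coro}\label{pinch}
For each $\rho\geq\rho_0$ and $\delta\in(0,1)$, there is a solution in $\mathscr P_\rho$ with $f(\delta,0)>\theta_0\delta$.
\end{coro}

\begin{proof}
Suppose not. Since $f(\delta,\cdot)$ is largest at $y=0$, Lemma \ref{eps} bounds all derivatives of $u$ on $\{r<\delta/2\}$, uniformly on $\mathscr P_\rho$. We have
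$$
r^4h(r,y)=u(re_1,y)\cdot\eta(e_1),
$$
so Taylor's formula bounds $h$ and $Dh$ there. They are bounded on $\{r\geq\delta/2\}$ by Proposition \ref{lip}.

The global H\"older gradient estimate (\cite{GT}, Ch.~13) and the Schauder estimates for \eqref{heq} now bound $h$ in $C^3$. By Proposition \ref{period}, $\mathscr P_\rho$ is precompact. This contradicts Proposition \ref{noncompact}.
\end{proof}

\section{The Graphical Case}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k=n-4$, and choose $\rho_j\to\infty$ and $\delta_j\to0$. By Corollary \ref{pinch}, there are solutions $f_j$ in $\mathscr P_{\rho_j}$ with $f_j(\delta_j,0)>\theta_0\delta_j$. After passing to a subsequence, $L_j\to L\in[L_-,L_+]$ and $f_j$ converges to an entire admissible function $f$.

The limit has period $2\pi L$ in each $y_i$. It is invariant under permutations and sign changes of the $y_i$, is nonincreasing in each $y_i\in[0,\pi L]$, and satisfies \eqref{norm}. The associated map $u$ is a stationary solution with $|Du|\leq4\Lambda$, which gives (a). It is smooth away from the axis.

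\emph{The origin is singular.} Otherwise, $f(\delta,0)<\theta_0\delta$ for some $\delta>0$, and the same holds for $f_j$ when $j$ is large. Lemma \ref{eps} then gives $f_j(\delta_j,0)\leq C\delta_j^2/\delta$, contradicting the choice of $f_j$.

\emph{The other points of the period cell are regular.} If $f$ were independent of $y$, then $f(1,0)=\theta$, and the origin would be regular by Lemma \ref{eps}. By symmetry and the strong maximum principle, it follows that for each $i$
$$
0<-f_{y_i}\leq\Lambda\quad\text{in }\{r>0,\ 0<y_i<\pi L\}.
$$
Let $y^*\in[0,\pi L]^k$ be nonzero. Near $y^*$, the function $f$ is nonincreasing in the variables with $0<y_i^*<\pi L$, and even about $y_i^*$ in the others. If there is a variable of the first kind, Proposition \ref{removable} shows that $(0,y^*)$ is regular.

Otherwise, $y_i^*=\pi L$ for some $i$. Let $y'$ be obtained by changing this coordinate to $\pi L/2$. Then $(0,y')$ is regular, so
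$$
f(r,y^*)\leq f(r,y')=O(r^2).
$$
By \eqref{regcrit}, $(0,y^*)$ is regular. We have shown that $\sing u=\{0\}\times2\pi L\Z^k$, and a rescaling gives the stated lattice.

\emph{Tangent cones.} Let $\bar f$ be a blow-up of $f$ at the origin. It is nonzero by \eqref{regcrit}. It is invariant under permutations and sign changes, nonincreasing in each $y_i>0$, and stable in $\{r>0,\ y_1>0\}$. By Lemma \ref{liouville}(a), it depends on $y$. Hence $-\bar f_{y_i}$ is a bounded positive Jacobi field on $\{r>0,\ y_i>0\}$ for each $i$.

Proposition \ref{removable} shows that $\bar f$ is regular at each point $(0,y^*)$ with $y^*\neq0$. The tangent cone thus has multiplicity one and a smooth link, and it is unique by Simon's theorem (\cite{S1}). This proves (b).

Finally, $|f(r,y)-f(r,0)|$ is bounded, so each blow-down of $f$ is independent of $y$. As in Lemma \ref{liouville}(a), it is nonzero and hence equals $\varphi_0r$. This proves (c).
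\end{proof}

\begin{proof}[Proof of Corollary \ref{ball}]
Choose a point of the axis whose distances to the lattice points are all distinct. Some ball about this point contains exactly $N$ lattice points and has none on its boundary. Restrict $u$ to this ball and rescale.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Blow-ups and blow-downs of $u$ are homogeneous Lipschitz stationary solutions, and the graphs converge with multiplicity one (e.g. see \cite{D1}). By Allard's theorem, limits of singular points are singular.

If $n=4$ and $\sing u$ is infinite, the singular points accumulate at a point or at infinity. A suitable blow-up or blow-down is then singular along a ray. If $\sing u$ contains a lattice of rank $n-3$, a blow-down is singular along an $(n-3)$-plane. Both conclusions contradict the bound $\dim\sing\leq n-4$ in \cite{D1}.
\end{proof}

\section{The Hypersurface Case}

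Let $k=n-3$. For a positive function $f$ on an open subset of $\R^2\times\R^k$, the hypersurface $\Sigma_f$ is minimal if and only if
\begin{equation}\label{SME}
\Delta f-\frac{D^2f(Df,Df)}{1+|Df|^2}=\frac1f .
\end{equation}
This is the symmetric minimal surface equation of \cite{FS}. When $f$ depends only on $r=|x|$ and $y$, it is \eqref{E} with the weight $W=rs$.

In this section, a \emph{solution} is a locally uniform limit of smooth positive solutions to \eqref{SME}. We use the following results of Fouladgar and Simon (\cite{FS}).
\begin{itemize}
\item[(F1)] If $f$ is a solution on a ball of radius $\delta$ and $f\leq K\delta$, then $|Df|\leq C(k,K)$ on the concentric ball of radius $\delta/2$.
\item[(F2)] There is $c_0>0$ such that $\sup f\geq c_0\delta$ on each ball of radius $\delta$ in the domain of a solution.
\item[(F3)] For each solution, $\Sigma_f$ is stationary with singular set $\{f=0\}\times\{0\}$, and this set has Hausdorff dimension at most $k$.
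\item[(F4)] Locally uniform convergence of solutions is smooth on $\{f>0\}$, and the hypersurfaces converge as multiplicity one varifolds.
\end{itemize}
By (F3), the intersection of $\{f>0\}$ with any connected open set is connected. Jacobi fields are now solutions to the linearization of \eqref{SME} on $\{f>0\}$, and stability again passes to limits.

\subsection{Estimates and Regularity}
We first prove the analogues of the results in Sec.~3.

\begin{prop}\label{lip2}
Let $\rho\geq1$, and let $f(r,y)$ be a smooth positive solution on $\{|x|\leq\rho\}$ that is periodic in each $y_i$. Suppose $f$ equals a constant $\beta$ on $\{r=\rho\}$, and $f(0,y_0)=1$ for some $y_0$. Then $f\leq\beta$ and $|Df|\leq C$.
\end{prop}

\begin{proof}
By \eqref{SME}, $f$ has no interior maximum, so $f\leq\beta$. Formula \eqref{Phi} reads $\Delta_W\Phi=\tr_MD^2\Phi+\Phi_r/r+\Phi_s/s$. It shows that the three functions
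$$
\Phi_1=r^2-\tfrac14\big(s-\tfrac\beta2\big)^2,\qquad\Phi_2=s^2-\tfrac14\big(r-\tfrac\rho2\big)^2,\qquad\Phi_3=r-\frac{s^2}{5\rho}
$$
satisfy $\Delta_W\Phi_i>0$ for $0<r<\rho$.

If $\beta>2$, then $\Phi_1$ is nonpositive on the axis and positive at some point where $f=\beta/2$. Its boundary value is then positive. In all cases, $\beta\leq4\rho$.

Along $M$, the functions $\Phi_2$ and $\Phi_3$ have positive $r$-derivative at the axis, so their maxima are attained on $\{r=\rho\}$. Since $\Phi_2>0$ for $r=\rho/2$, we obtain
$$
\beta\geq\rho/4,\qquad f^2\geq\beta^2-5\rho(\rho-r).
$$
Hence $0\leq f_r\leq10$ on $\{r=\rho\}$, and $f\geq\rho/8$ on the collar $\{r\geq\frac{199}{200}\rho\}$.

Since $f\leq4\rho$, (F1) bounds $|Df|$ on $\{r\leq\frac{199}{200}\rho\}$. In the collar, \eqref{Phi} and \eqref{nu} give
$$
\Delta_W\frac1v\leq\frac1{s^2v}\leq\frac{64}{\rho^2v},\qquad\Delta_We^{12s/\rho}\geq\frac{144}{\rho^2}(1-v^{-2})\,e^{12s/\rho}.
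$$
At an interior maximum of $ve^{12s/\rho}$ we therefore have $144(1-v^{-2})\leq64$, so $v<2$. As $v$ is bounded on both boundary components of the collar, the proposition follows.
\end{proof}

\begin{lem}\label{liouville2}
Let $f(r,y)$ be an entire Lipschitz solution that is nondecreasing in each $y_i$. Then $f$ is not stable in $\{f>0\}$.
\end{lem}

\begin{proof}
Suppose it is. As in Lemma \ref{liouville}(b), the translates $f(r,y-\tau\one)$ converge to a stable solution independent of $y$. A blow-down of this solution is stable and of the form $\varphi r$. By (F2) and \eqref{SME}, $\varphi=1$. The linearized operator at $f=r$ is
$$
\frac12\Big(w_{rr}+\frac2rw_r+\frac2{r^2}w\Big)+\Delta_yw .
$$
It multiplies $r^{-1/2}\cos(\log r)\prod_i\sin(\delta y_i)$ by $\frac3{8r^2}-k\delta^2$. We reach a contradiction as in Lemma \ref{liouville}(a).
\end{proof}

\begin{lem}\label{removable2}
Let $f$ be a Lipschitz solution near a point $\xi^*\in\R^{2+k}$. If $f$ has a bounded positive Jacobi field $J$ on $\{f>0\}$ near $\xi^*$, then $f(\xi^*)>0$.
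\end{lem}

\begin{proof}
Suppose $\xi^*=0$ and $f(0)=0$. By (F2), we may define
$$
a(\tau):=\max\{J(\xi):|\xi|\leq\tau,\ f(\xi)\geq c_0\tau/2\}.
$$
Choose $\tau_j\to0$ such that $a(\tau)\leq2a(\tau_j)$ for all $\tau\leq\tau_j$. After passing to a subsequence, $\tau_j^{-1}f(\tau_j\,\cdot)$ converges to a homogeneous solution $\bar f$. By the Harnack inequality, $J(\tau_j\,\cdot)/a(\tau_j)$ converges on $\{\bar f>0\}$ to a positive Jacobi field $\bar J$. By (F2), there is a unit vector $\xi_0$ with $\bar f(\xi_0)\geq c_0$. The choice of $\tau_j$ gives $\bar J(\tau\xi_0)\leq2$ for $\tau\leq1$.

Let $\Sigma$ be the regular part of the link of $\Sigma_{\bar f}$. It is connected. The function $Z=\bar J/v$ solves the Jacobi equation of $\Sigma_{\bar f}$. This is \eqref{polar} with $W=1$ and $V=|A_\Sigma|^2$. We have $V>0$, because the circles $\{|z|=\bar f(x,y)\}$ have nonzero normal curvature.

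By (F3), the singular set of the link has codimension at least three, and hence zero capacity. There are thus compactly supported functions $\zeta_j\to1$ on $\Sigma$ with $\int_\Sigma|\nabla\zeta_j|^2\to0$. For large $j$ we have $q(\zeta_j)<0$. Lemma \ref{growth} now contradicts the bound on $\bar J(\tau\xi_0)$.
\end{proof}

\subsection{The Branch and Its Limit}
\begin{proof}[Proof of Theorem \ref{hyper}]
Let $f_0(r)$ be the smooth solution with $f_0(0)=1$ (see \cite{Al}). It satisfies
$$
f_0''=(1+f_0'^2)\Big(\frac1{f_0}-\frac{f_0'}r\Big),
$$
which implies $0<f_0'\leq r$ for $r>0$. Hence $f_0$ is entire, and it is Lipschitz by Proposition \ref{lip2}. The Jacobi field $f_0-rf_0'$ equals one at $r=0$, and it has a first zero $r_0$ by Lemma \ref{liouville2}.

\emph{The branch.} Fix $\rho>\max\{r_0,2\}$. Define $\lambda_1$, $\psi_1$, $L_*$, $\mathcal X$, and $\mathcal Y$ as in Sec.~4.1, now on the disk $B_\rho\subset\R^2$ and with $o=(0,\frac\pi2\one)$. Let $F(L,w)$ be the equation \eqref{SME} for $f=f_0+w$, on the connected open set
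$$
\mathcal O:=\{(L,w):L>0,\ f_0+w>0\text{ on }\overline B_\rho\times\T^k\}.
$$
The proof of Lemma \ref{hyp} applies, since $f_0-rf_0'$ does not vanish at $o$. Let $\mathscr P_\rho$ be the set of zeros of $F$ such that
$$
f_{x_1}>0\ \text{ in }U':=\{|x|<\rho,\ x_1>0\}\times\T^k,\qquad f_{t_1}>0\ \text{ in }U .
$$

The condition on $f_{t_1}$ is treated exactly as in Proposition \ref{noncompact}, with the sign reversed. The only zero of $F$ that is independent of $t$ is $w=0$, because $f(o)=1$.

For the other condition, note that $f_{x_1}$ is a Jacobi field. For every zero of $F$ it is nonnegative on $\partial U'$, because $f\leq\beta$. The fact used in Proposition \ref{noncompact} therefore shows that positivity in $U'$ is an open condition. It holds for $f_0$. It is also closed, by the strong maximum principle: if $f_{x_1}\equiv0$, then $f\equiv\beta$, which is not a solution. We conclude as before that $\mathscr P_\rho$ is not precompact in $\mathcal O$.

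\emph{The period.} The upper bound in Proposition \ref{period} holds with Proposition \ref{lip2} and Lemma \ref{liouville2} in place of Proposition \ref{lip} and Lemma \ref{liouville}(b).

For the lower bound, set $\hat f(r):=f(r,\frac{\pi L}2\one)\geq1$. If $L$ is small, the gradient bound gives $|f-\hat f|\leq\frac12$. Hence $\ell_s=1/f\leq2$, and $W=rf$ is comparable to $r\hat f(r)$. Since $W_{ss}=0$, the argument of Proposition \ref{period} applies with $r\hat f(r)$ in place of $r^3$. Thus $L_-\leq L\leq L_+$ on $\mathscr P_\rho$ for all large $\rho$.

\emph{The limit.} Each solution in $\mathscr P_\rho$ attains its minimum at the origin. If $f(0,0)$ were bounded away from zero on $\mathscr P_\rho$, then Proposition \ref{lip2} and elliptic estimates would make $\mathscr P_\rho$ precompact in $\mathcal O$. We may therefore choose $\rho_j\to\infty$ and solutions $f_j$ in $\mathscr P_{\rho_j}$ with $f_j(0,0)\to0$.

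A subsequence converges to an entire Lipschitz solution $f$ of period $2\pi L$, with the same symmetries, such that
$$
f(0,0)=0,\qquad f(0,\tfrac{\pi L}2\one)=1 .
$$
In particular, $f$ depends on each $y_i$. It also depends on $r$, since otherwise it would attain a positive maximum, contrary to \eqref{SME}. By the strong maximum principle, $f_{y_i}>0$ on $\{f>0,\ 0<y_i<\pi L\}$ and $f_{x_1}>0$ on $\{f>0,\ x_1>0\}$. These Jacobi fields are bounded.

By Lemma \ref{removable2} and rotational symmetry, $f>0$ wherever $x\neq0$ or $0<y_i<\pi L$ for some $i$. Monotonicity in $y_i$ then gives $f>0$ wherever $y_i=\pi L$. Hence
$$
\{f=0\}=\{0\}\times2\pi L\Z^k .
$$
After rescaling, (F3) shows that $\Sigma_f$ is stationary with the stated singular set. It is closed and connected, and it has Euclidean volume growth because $f$ is Lipschitz. Each blow-down of $f$ is homogeneous and independent of $y$, so it equals $r$ by (F2) and \eqref{SME}.
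\end{proof}

\section{Remarks}

Our examples are unstable, because their tangent cones at infinity are. Instability enters the construction twice: it starts the branch, and it prevents the period from tending to infinity. This is why we use the cone $\mathbf C$ in $\R^9$. The Lawson--Osserman cone in $\R^7$ is area-minimizing, so the argument does not apply to it. We do not know whether Theorem \ref{main} holds in codimension three, or whether an entire Lipschitz minimal graph with several isolated singularities can be stable.

The problem in \cite{D2} is not settled here when $n=4$. By Proposition \ref{sharp}, an entire example over $\R^4$ would have finitely many singular points, and so it could not be periodic. In higher dimensions, we also do not know how to obtain an entire Lipschitz example with a prescribed finite number of singularities.

Finally, the tangent cones in Theorem \ref{main}(b) are graphical minimal cones with an isolated singularity, of codimension five, in every dimension $n\geq5$. Our argument does not identify them. It would be interesting to know whether they are invariant under all rotations of the $y$ variables, and whether the tangent cones at the singular points in Theorem \ref{hyper} are quadratic.

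\begin{thebibliography}{99}

\bibitem{Al} H. Alencar, \emph{Minimal hypersurfaces of $\R^{2m}$ invariant by $SO(m)\times SO(m)$}, Trans. Amer. Math. Soc. \textbf{337} (1993), 129--141.

\bibitem{A} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem{BOS} A. Bhattacharya, G. Orriols, and A. Skorobogatova, \emph{Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs}, preprint (2026).

\bibitem{CHS} L. Caffarelli, R. Hardt, and L. Simon, \emph{Minimal surfaces with isolated singularities}, Manuscripta Math. \textbf{48} (1984), 1--18.

\bibitem{CR} M. G. Crandall and P. H. Rabinowitz, \emph{Bifurcation from simple eigenvalues}, J. Funct. Anal. \textbf{8} (1971), 321--340.

\bibitem{D1} B. Dimler, \emph{Partial regularity for Lipschitz solutions to the minimal surface system}, Calc. Var. Partial Differential Equations \textbf{62} (2023).

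\bibitem{D2} B. Dimler, \emph{Minimal submanifolds with multiple isolated singularities}, arXiv:2409.20327.

\bibitem{DG} B. Dimler and F. Gaia, \emph{Special Lagrangians with multiple isolated singularities}, arXiv:2607.26302.

\bibitem{DY} W. Ding and Y. Yuan, \emph{Resolving the singularities of the minimal Hopf cones}, J. Partial Differential Equations \textbf{19} (2006), 218--231.

\bibitem{FC} D. Fischer-Colbrie, \emph{Some rigidity theorems for minimal submanifolds of the sphere}, Acta Math. \textbf{145} (1980), 29--46.

\bibitem{FS} K. Fouladgar and L. Simon, \emph{The symmetric minimal surface equation}, Indiana Univ. Math. J. \textbf{69} (2020), 331--366; arXiv:2301.09113.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{HS} A. Halavati and L. Spolaor, \emph{On cylindrical singularities of minimal hypersurfaces}, arXiv:2610.10754.

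\bibitem{LO} H. B. Lawson, Jr. and R. Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. \textbf{139} (1977), 1--17.

\bibitem{Mo} J. Moser, \emph{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. \textbf{14} (1961), 577--591.

\bibitem{NZ} Z. Nie and Y. Zhang, \emph{On instability of Type (II) Lawson--Osserman cones}, arXiv:2003.13286.

\bibitem{P} T. Pacini, \emph{Special Lagrangian conifolds, II: gluing constructions in $\mathbb C^m$}, Proc. Lond. Math. Soc. \textbf{107} (2013), 225--266.

\bibitem{R} P. H. Rabinowitz, \emph{Some global results for nonlinear eigenvalue problems}, J. Funct. Anal. \textbf{7} (1971), 487--513.

\bibitem{SW} J. Shi and X. Wang, \emph{On global bifurcation for quasilinear elliptic systems on bounded domains}, J. Differential Equations \textbf{246} (2009), 2788--2812.

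\bibitem{S1} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem{S2} L. Simon, \emph{A general asymptotic decay lemma for elliptic problems}, Handbook of Geometric Analysis, No.~1, Int. Press, 2008, 381--411.

\bibitem{NS} N. Smale, \emph{Minimal hypersurfaces with many isolated singularities}, Ann. of Math. \textbf{130} (1989), 603--642.

\bibitem{T} V. G. Tkachev, \emph{A periodic minimal hypersurface in Euclidean 4-space with Clifford cone singularities}, arXiv:2610.37453.

\bibitem{To} J. F. Toland, \emph{On the existence of a wave of greatest height and Stokes's conjecture}, Proc. Roy. Soc. London Ser. A \textbf{363} (1978), 469--485.

\bibitem{XYZ} X. Xu, L. Yang, and Y. Zhang, \emph{Dirichlet boundary values on Euclidean balls with infinitely many solutions for the minimal surface system}, J. Math. Pures Appl. \textbf{129} (2019), 266--300.

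\end{thebibliography}

\end{document}
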